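\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{hyperref}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\dist}{dist}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Ar}{\mathscr{A}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{definition}
\newtheorem{deff}{Definition}[section]
\theoremstyle{plain}
\newtheorem{teo}[deff]{Theorem}
\newtheorem{lem}[deff]{Lemma}
\newtheorem{prop}[deff]{Proposition}
\newtheorem{cor}[deff]{Corollary}

\begin{document}

\title[Bergman Spaces on Arbitrary Open Sets]{Bergman Spaces on Arbitrary Open Sets: Projections, Discretization, Duality}
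\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Math Subject Classification 2020}: 30H20, 46E15, 46B03.}

\begin{abstract}
We prove that, for every open subset $\Omega$ of $\C$ and every $p\in[1,\infty)$, the Bergman space $A^p(\Omega)$ is the range of a projection of $L^p(\Omega)$ of norm at most $Cp$, where $C$ is an absolute constant. This order of growth is optimal. It follows that $A^p(\Omega)$ is isomorphic to $\ell^p$ whenever it is infinite-dimensional. The new case is $p>2$. For $1<p<\infty$ we also treat first order elliptic systems on $\R^n$ and Muckenhoupt weights.
\end{abstract}

\maketitle

\section{Introduction}

Given an open subset $\Omega$ of $\C$ and $p\in[1,\infty)$, the Bergman space $A^p(\Omega)$ consists of the holomorphic functions in $L^p(\Omega)$. When $\Omega$ is the unit disc $\D$, the linear structure of these spaces is well understood, and rests on the existence of bounded projections of $L^p(\D)$ onto $A^p(\D)$ (cf.~\cite{ZJ,ForelliRudin,HKZ}). Such projections lead, for instance, to the description of the dual space, to the atomic decompositions of Coifman and Rochberg~\cite{CoifmanRochberg}, and to the theorem of Lindenstrauss and Pe\l czy\'nski~\cite{LP} that $A^p(\D)$ is isomorphic to $\ell^p$.

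On a general open set the obvious candidate, namely the orthogonal projection of $L^2(\Omega)$ onto $A^2(\Omega)$, is of little help. It may be unbounded on $L^p(\Omega)$ even when $\Omega$ is simply connected (cf.~\cite{Hedenmalm,LanzaniStein} and the survey~\cite{Zeytuncu}). In fact, no single operator can serve all exponents: on the punctured disc, $1/z$ belongs to $A^p$ for $p<2$, but not to the closure of $A^2$. One then has to look for projections adapted to $p$, as Chakrabarti and Edholm~\cite{ChakrabartiEdholm} did for Reinhardt domains. In one variable, two classical constructions are available. If $\varphi$ maps $\D$ conformally onto $\Omega$, then $u\mapsto (u\circ\varphi)(\varphi')^{2/p}$ reduces every question of this kind to the disc. If $p<2$, one may instead lift to the universal covering and apply the reproducing formula of Bers~\cite{Bers} for automorphic forms of weight $2/p$; for $p=1$, Fletcher~\cite{Fletcher} obtained the isomorphism with $\ell^1$ in this way. The kernel in this formula is integrable for the hyperbolic measure only when $p<2$, so that neither construction applies to a general open set when $p>2$.

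This leaves the following problem: \emph{is $A^p(\Omega)$ complemented in $L^p(\Omega)$ for every open subset $\Omega$ of $\C$ and every $p>2$, and is it isomorphic to $\ell^p$ when it is not trivial?} To the best of our knowledge both questions were open, and we know of no earlier proof that these spaces have a basis. We answer them in the affirmative. More precisely, with no assumption on $\Omega$, we show that:
\begin{itemize}
\item for every $p\in[1,\infty)$ there is a projection of $L^p(\Omega)$ onto $A^p(\Omega)$ of norm at most $Cp$, where $C$ is an absolute constant, while on the disc every projection has norm at least $p/(4\pi\ee^2)$ (Theorem~\ref{teo:plane});
\item $A^p(\Omega)$ admits an atomic decomposition whose coefficients are samples, and is either finite-dimensional or isomorphic to $\ell^p$, with constants independent of $\Omega$ (Theorem~\ref{teo:atomic} and Corollary~\ref{cor:lp});
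\item for $p>1$, there is a \emph{linear} operator which solves $\bar\partial u=f$ in $L^p(\Omega)$ whenever this is possible, and does so with minimal norm up to a factor independent of $\Omega$ (Corollary~\ref{cor:solution}).
\end{itemize}
For $p\in(1,\infty)$ we use no complex analysis. The existence of the projection and its consequences will therefore be proved for every square elliptic system of the first order with constant coefficients on $\R^n$, and for every Muckenhoupt weight (Theorem~\ref{teo:main}).

By duality, the problem amounts to removing from a Sobolev function of exponent $p'$, in a linear way, a part which vanishes outside $\Omega$. It is thus related to the theory of traces of Sobolev functions. Linear extension operators are available there for arbitrary closed sets if $p'>n$ (cf.~\cite{Shvartsman}), which in the plane is again the range $p<2$, and for sufficiently thick sets otherwise (cf.~\cite{VT}). We do not use these results, and we never examine the geometry of $\Omega$. Instead, we treat finitely many functions at a time, and regard them as one map $F$ with values in a finite-dimensional $\ell^{p'}$ space. Linearity then becomes the requirement that a suitable modification of $F$ take its values in a prescribed subspace. This modification is allowed to depend nonlinearly on $F$, and we build it along the level sets of a maximal function (Proposition~\ref{prop:key}). The Hahn--Banach theorem finally provides a single operator.

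Some ingredients of this argument are classical. The passage from finite-dimensional information to a projection is in the spirit of Lindenstrauss~\cite{Lindenstrauss}; for Lipschitz functions, the link between linear extension operators and Banach-valued extensions is studied in~\cite{BB}. Truncation along the level sets of a maximal function goes back at least to Liu~\cite{Liu}, and the pointwise inequality on which it relies is of the kind considered by Haj\l asz~\cite{Hajlasz}. We point out that our projections are not explicit, and that the method is confined to square systems of the first order: we make no claim about harmonic functions or holomorphic functions of several variables.

The paper is organized as follows. Section~\ref{sec:2} fixes the notation and contains the results on maximal functions and Lipschitz maps. In Section~\ref{sec:3} we construct the projections. Section~\ref{sec:4} deals with sampling, atomic decomposition, and the isomorphism with $\ell^p$, and Section~\ref{sec:5} with dual spaces and solution operators.

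\section{Preliminaries}\label{sec:2}

\subsection{Elliptic Systems and Bergman Spaces}

We fix $n\ge 2$, $N\ge 1$, and an operator $\Dc=\sum_{i=1}^n a_i\partial_i$ on $\R^n$, where the $a_i$ are complex $N\times N$ matrices such that $\sum_i \xi_i a_i$ is invertible for every non-zero $\xi\in\R^n$. The main example is $\bar\partial$ on $\C=\R^2$; other examples are the Dirac operator of Clifford analysis and the operator $\dd+\dd^*$ on differential forms. Unless otherwise stated, functions take values in $\C^N$. We use the bilinear pairing $\langle v,u\rangle=\int v\cdot u$, for which the transpose of $\Dc$ is $\Dc^\dag=-\sum_i a_i^T\partial_i$.

The inverse of the symbol of $\Dc^\dag$ is homogeneous of degree $-1$, hence locally integrable. Its inverse Fourier transform $K$ is a matrix-valued function which is smooth away from $0$ and homogeneous of degree $1-n$ (cf.~\cite[Section 7.1]{Hormander}), and
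\begin{equation}\label{eq:K}
\Dc^\dag(K*v)=v=K*(\Dc^\dag v)\qquad\text{for every } v\in C^\infty_c(\R^n).
\end{equation}

\begin{deff}
Take $p\in(1,\infty)$, and let $p'$ be the conjugate exponent. Given a measurable function $w\colon\R^n\to(0,\infty)$, we set $w'\coloneqq w^{1-p'}$ and
\[
[w]_p\coloneqq\sup_Q\Big(\frac1{\abs Q}\int_Q w\Big)\Big(\frac1{\abs Q}\int_Q w'\Big)^{p-1},
\]
where $Q$ runs through the cubes of $\R^n$. We denote with $\Ar_p$ the Muckenhoupt class of the $w$ such that $[w]_p<\infty$.

For $w\in\Ar_p$ and an open subset $\Omega$ of $\R^n$, we endow $L^p(\Omega,w)$ with the norm $u\mapsto(\int_\Omega\abs u^p w)^{1/p}$, and we define $A^p_\Dc(\Omega,w)$ as the space of the $u\in L^p(\Omega,w)$ such that $\Dc u=0$ in the sense of distributions.
\end{deff}

Notice that $w'\in\Ar_{p'}$, that $C^\infty_c(\Omega)$ is dense in $L^{p'}(\Omega,w')$, and that the above pairing identifies the dual of $L^{p'}(\Omega,w')$ with $L^p(\Omega,w)$. Thus, $A^p_\Dc(\Omega,w)$ is the annihilator of $\Dc^\dag C^\infty_c(\Omega)$; in particular, it is closed. Its elements are smooth by ellipticity. By the usual interior estimates and a rescaling, there is a constant $C>0$, depending only on $\Dc$, such that
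\begin{equation}\label{eq:interior}
\sup_W\abs{\nabla u}\le \frac{C}{\ell(W)}\,\frac{1}{\abs{2W}}\int_{2W}\abs u
\end{equation}
for every cube $W$, with side $\ell(W)$, and for every solution $u$ of $\Dc u=0$ on the concentric cube $2W$.

\subsection{Maximal Functions}

\begin{deff}
Let $\Mc$ be the centred Hardy--Littlewood maximal operator. For $v\in C^\infty_c(\R^n)$ we define
\[
(\Nc v)(x)\coloneqq(\Mc v)(x)+\sum_{i=1}^n\sup_{r>0}\,\abs[\Big]{\int_{\abs{x-z}>r}(\partial_iK)(x-z)v(z)\,\dd z}.
\]
For $p\in(1,\infty)$ and $w\in\Ar_p$, we denote with $\nu(p,w)$ the norm of $\Nc$ on $L^{p'}(\R^n,w')$.
\end{deff}

The kernels $\partial_iK$ are smooth away from $0$ and homogeneous of degree $-n$, and they have integral $0$ on every annulus centred at $0$ by the divergence theorem. Consequently, $\Nc v$ is bounded and lower semi-continuous. In addition, the classical theory of maximal singular integrals (cf.~\cite[Chapters 2, 5, and 7]{Grafakos}) shows that $\nu(p,w)$ is bounded in terms of $\Dc$, $p$, and $[w]_p$, and that
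\begin{equation}\label{eq:nu}
\nu(p,1)\le C\max(p,p')
\end{equation}
for some $C$ depending only on $\Dc$.

\begin{lem}\label{lem:pointwise}
There is a constant $C_1>0$, depending only on $\Dc$, such that
\[
\abs{(K*v)(x)-(K*v)(y)}\le C_1\abs{x-y}\big((\Nc v)(x)+(\Nc v)(y)\big)
\]
for every $v\in C^\infty_c(\R^n)$ and for every $x,y\in\R^n$.
\end{lem}

\begin{proof}
Set $r\coloneqq\abs{x-y}$. Splitting into dyadic annuli, we see that the contribution of the $z$ with $\abs{z-x}\le 2r$ is controlled by
\[
\int_{\abs{z-x}\le 2r}\frac{\abs{v(z)}}{\abs{x-z}^{n-1}}\,\dd z+\int_{\abs{z-y}\le 3r}\frac{\abs{v(z)}}{\abs{y-z}^{n-1}}\,\dd z\le Cr\big((\Mc v)(x)+(\Mc v)(y)\big).
\]
If $\abs{z-x}>2r$, then Taylor's formula gives
\[
K(y-z)-K(x-z)=\sum_{i=1}^n(y_i-x_i)(\partial_iK)(x-z)+O\big(r^2\abs{x-z}^{-n-1}\big).
\]
The sum contributes at most $r(\Nc v)(x)$, and the remainder at most $Cr(\Mc v)(x)$.
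\end{proof}

\subsection{Lipschitz Maps with Values in a Subspace}

We shall use Whitney's extension theorem in the following form (cf.~\cite{JLS}): there is a constant $c\ge1$, depending only on $n$, such that every $L$-Lipschitz map from a non-empty subset of $\R^n$ into a Banach space has a $cL$-Lipschitz extension to $\R^n$, with values in the same space. We set
\[
\alpha\coloneqq 4c+3,\qquad \kappa\coloneqq 2\alpha+1,\qquad \gamma\coloneqq 6(\alpha+\kappa).
\]
In this subsection, $B$ is a finite-dimensional normed space and $Z$ is a vector subspace of $B$. It is essential that no constant depends on $B$ or $Z$.

\begin{lem}\label{lem:near}
Take $L>0$ and an $L$-Lipschitz map $H\colon\R^n\to B$. Then, there is an $\alpha L$-Lipschitz map $P\colon\R^n\to Z$ such that $\norm{P-H}\le\alpha\dist(H,Z)$ pointwise.
\end{lem}

\begin{proof}
The function $r\coloneqq\dist(H,Z)/L$ is $1$-Lipschitz. Let $\Lambda$ be a maximal subset of $\R^n$ such that $3\abs{x-y}\ge r(x)+r(y)$ for any two distinct $x,y\in\Lambda$. For $y\in\Lambda$, let $P(y)$ be a point of $Z$ nearest to $H(y)$. For distinct $x,y\in\Lambda$,
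\[
\norm{P(x)-P(y)}\le L\big(r(x)+\abs{x-y}+r(y)\big)\le 4L\abs{x-y},
\]
so that $P$ extends to a $4cL$-Lipschitz map from $\R^n$ into $Z$.

Now, take $x\in\R^n$. There is $y\in\Lambda$ with $\abs{x-y}\le r(x)$. This is clear if $x\in\Lambda$; otherwise, maximality provides $y\in\Lambda$ with $3\abs{x-y}<r(x)+r(y)\le 2r(x)+\abs{x-y}$. Since then $r(y)\le 2r(x)$,
\[
\norm{P(x)-H(x)}\le 4cL\abs{x-y}+Lr(y)+L\abs{x-y}\le\alpha Lr(x).\qedhere
\]
\end{proof}

If $H$ is modified on some set, a new application of Lemma~\ref{lem:near} may change $P$ everywhere. The next lemma shows how to confine the change to the same set. It will be applied an unbounded number of times, so that the constants in its conclusion must be exactly those in its assumptions.

\begin{lem}\label{lem:step}
Take $L>0$, an $(L/2)$-Lipschitz map $H_0\colon\R^n\to B$, and an $L$-Lipschitz map $H_1\colon\R^n\to B$. Let $G_0\colon\R^n\to Z$ be a $(\gamma L/2)$-Lipschitz map such that $\norm{G_0-H_0}\le\kappa\dist(H_0,Z)$. Then, there is a $\gamma L$-Lipschitz map $G_1\colon\R^n\to Z$ such that $\norm{G_1-H_1}\le\kappa\dist(H_1,Z)$, and such that $G_1=G_0$ wherever $H_1=H_0$.
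\end{lem}

\begin{proof}
\textsc{Step I} Set $d\coloneqq\dist(H_1,Z)$ and $\Delta\coloneqq\norm{H_1-H_0}$. These functions are Lipschitz, with constants $L$ and $3L/2$, respectively. Since $\dist(H_0,Z)\le d+\Delta$,
\begin{equation}\label{eq:old}
\norm{G_0-H_1}\le\kappa d+(\kappa+1)\Delta.
\end{equation}
Let $P$ be the map which Lemma~\ref{lem:near} associates with $H_1$. On the open set $O\coloneqq\{d+\Delta>0\}$ we define
\[
t\coloneqq\frac{2\Delta}{d+2\Delta},\qquad G_1\coloneqq(1-t)G_0+tP,
\]
while outside $O$ we define $G_1\coloneqq G_0$. Then, $G_1$ takes values in $Z$ and equals $G_0$ wherever $\Delta=0$. Outside $O$ we have $G_1=H_1$ by~\eqref{eq:old}. On $O$,
\[
\norm{G_1-H_1}\le\frac{d\big(\kappa d+(\kappa+1)\Delta\big)+2\Delta\alpha d}{d+2\Delta}=\kappa d,
\]
since $\kappa+1+2\alpha=2\kappa$.

\textsc{Step II} It remains to estimate the Lipschitz constant of $G_1$. Take $x,y\in\R^n$, and assume first that the segment $[x,y]$ is contained in $O$. Parametrize it by arc length. The restrictions of $t$ and $G_1$ are then Lipschitz, and almost everywhere
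\[
\abs{\dot t}=\frac{2\abs{d\dot\Delta-\Delta\dot d}}{(d+2\Delta)^2}\le\frac{3L}{d+2\Delta}.
\]
On the other hand, $\norm{P-G_0}\le(\alpha+\kappa)(d+2\Delta)$ by~\eqref{eq:old}. Since $\alpha\le\gamma/2$, we infer that
\[
\norm{\dot G_1}\le(1-t)\frac{\gamma L}2+t\alpha L+3(\alpha+\kappa)L\le\gamma L,
\]
whence $\norm{G_1(x)-G_1(y)}\le\gamma L\abs{x-y}$.

If, instead, $[x,y]$ contains a point $z\notin O$, then $d(z)=0$ and $G_1(z)=H_1(z)$, so that
\[
\norm{G_1(x)-G_1(z)}\le\kappa d(x)+L\abs{x-z}\le(\kappa+1)L\abs{x-z}.
\]
The same holds with $y$ in place of $x$. As $\kappa+1\le\gamma$ and $\abs{x-z}+\abs{z-y}=\abs{x-y}$, the proof is complete.
\end{proof}

\begin{prop}\label{prop:key}
Take a map $F\colon\R^n\to B$ and a bounded Borel function $g\colon\R^n\to[0,\infty)$ such that
\[
\norm{F(x)-F(y)}\le\abs{x-y}\big(g(x)+g(y)\big)
\]
for every $x,y\in\R^n$. Take $\eps>\inf g$. Then, there is a Lipschitz map $G\colon\R^n\to Z$ such that $G=F$ on $F^{-1}(Z)$ and
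\[
\norm{\partial_iG}\le 4c\gamma\max(g,\eps)
\]
almost everywhere, for every $i=1,\dots,n$.
\end{prop}

\begin{proof}
For $k\in\N=\{0,1,\dots\}$, set $E_k\coloneqq\{g\le 2^k\eps\}$ and $L_k\coloneqq 2^{k+1}c\eps$. The sets $E_k$ are non-empty and increase with $k$, and there is $\bar k$ such that $E_{\bar k}=\R^n$. Since $F$ is $2^{k+1}\eps$-Lipschitz on $E_k$, there is an $L_k$-Lipschitz map $F_k\colon\R^n\to B$ which equals $F$ on $E_k$. In particular, $F_{k+1}=F_k$ on $E_k$, and $F_{\bar k}=F$.

Let $G_0$ be the map which Lemma~\ref{lem:near} associates with $F_0$. Since $\alpha\le\kappa\le\gamma$, repeated applications of Lemma~\ref{lem:step} yield $\gamma L_k$-Lipschitz maps $G_k\colon\R^n\to Z$ such that
\[
\norm{G_k-F_k}\le\kappa\dist(F_k,Z)\qquad\text{and}\qquad G_{k+1}=G_k\ \text{ on } E_k.
\]
Set $G\coloneqq G_{\bar k}$. The first property shows that $G=F$ on $F^{-1}(Z)$. The second one shows that $G=G_k$ on $E_k$ for every $k\le\bar k$. Since the derivatives of two Lipschitz maps agree almost everywhere on the set where the maps agree, $\norm{\partial_iG}\le\gamma L_k$ almost everywhere on $E_k$. To conclude, observe that $L_0=2c\eps$, and that $L_k\le 4cg$ on $E_k\setminus E_{k-1}$ for $k\ge1$.
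\end{proof}

\section{Projections}\label{sec:3}

\begin{teo}\label{teo:main}
There is a constant $C_0>0$, depending only on $\Dc$, with the following property. Take $p\in(1,\infty)$, $w\in\Ar_p$, and an open subset $\Omega$ of $\R^n$. Then, there is a linear projection $\Pi$ of $L^p(\Omega,w)$ onto $A^p_\Dc(\Omega,w)$ such that $\norm\Pi\le C_0\,\nu(p,w)$.
\end{teo}

\begin{teo}\label{teo:plane}
There is an absolute constant $C>0$ such that, for every $p\in[1,\infty)$ and for every open subset $\Omega$ of $\C$, there is a linear projection of $L^p(\Omega)$ onto $A^p(\Omega)$ with norm at most $Cp$. Conversely, every linear projection of $L^p(\D)$ onto $A^p(\D)$ has norm at least $p/(4\pi\ee^2)$.
\end{teo}

We begin with Theorem~\ref{teo:main}. Fix $p$, $w$, and $\Omega$ as in its statement, and set
\[
X\coloneqq C^\infty_c(\Omega),\qquad Y\coloneqq\Dc^\dag X\subseteq X,\qquad U\coloneqq L^p(\Omega,w),\qquad A\coloneqq A^p_\Dc(\Omega,w).
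\]
We endow $X$ with the norm of $L^{p'}(\Omega,w')$.

\begin{deff}
We say that a linear map $R\colon X\to L^{p'}(\Omega,w')$, not necessarily continuous, is \emph{admissible} if $R$ vanishes on $Y$ and $\langle Rv,h\rangle=\langle v,h\rangle$ for every $v\in X$ and for every $h\in A$.
\end{deff}

The transpose of a bounded projection onto $A$ is admissible. The next result provides admissible maps which are bounded, in the mean, on a given finite family.

\begin{prop}\label{prop:finite}
There is a constant $C_0>0$, depending only on $\Dc$, such that for every $m\ge1$ and for every non-zero $v_1,\dots,v_m\in X$ there is an admissible map $R$ with
\[
\Big(\sum_{j=1}^m\norm{Rv_j}_{L^{p'}(\Omega,w')}^{p'}\Big)^{1/p'}\le C_0\,\nu(p,w)\Big(\sum_{j=1}^m\norm{v_j}_{L^{p'}(\Omega,w')}^{p'}\Big)^{1/p'}.
\]
\end{prop}

\begin{proof}
\textsc{Step I} Let $B$ be the space $(\C^N)^m$, endowed with the norm $z\mapsto(\sum_j\abs{z_j}^{p'})^{1/p'}$, and define
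\[
F=(F_j)_j\coloneqq(K*v_j)_j\colon\R^n\to B,\qquad g\coloneqq C_1\Big(\sum_{j=1}^m(\Nc v_j)^{p'}\Big)^{1/p'}.
\]
By Lemma~\ref{lem:pointwise} and Minkowski's inequality, $F$ and $g$ satisfy the assumptions of Proposition~\ref{prop:key}; in particular, $F$ is Lipschitz. In addition, $\inf g=0$ since $g\in L^2(\R^n)$, and
\begin{equation}\label{eq:g}
\norm g_{L^{p'}(\R^n,w')}\le C_1\nu(p,w)\Big(\sum_{j=1}^m\norm{v_j}_{L^{p'}(\Omega,w')}^{p'}\Big)^{1/p'}.
\end{equation}

Next, consider the vector spaces
\[
\Theta\coloneqq\Big\{\theta\in\C^m\colon\sum_j\theta_jv_j\in Y\Big\},\qquad Z\coloneqq\Big\{z\in B\colon\sum_j\theta_jz_j=0\ \text{ for every }\theta\in\Theta\Big\}.
\]
If $\theta\in\Theta$, then $\sum_j\theta_jv_j=\Dc^\dag\phi$ for some $\phi\in C^\infty_c(\Omega)$, and $\sum_j\theta_jF_j=\phi$ by~\eqref{eq:K}. Applying this remark to a basis of $\Theta$, we find a compact subset $S$ of $\Omega$ such that $F(x)\in Z$ for every $x\notin S$. We may assume that $S$ contains the supports of the $v_j$.

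\textsc{Step II} Take $\eps>0$, and let $G=(G_j)_j\colon\R^n\to Z$ be the map provided by Proposition~\ref{prop:key}, so that $G=F$ outside $S$. Since $\sum_j\theta_jG_j=0$ for every $\theta\in\Theta$, the formula
\[
R\Big(y+\sum_j\theta_jv_j\Big)\coloneqq\sum_j\theta_j\Dc^\dag G_j\qquad(y\in Y,\ \theta\in\C^m)
\]
defines a linear map $R$ on the subspace generated by $Y$ and the $v_j$, and this map vanishes on $Y$. Each $Rv_j$ is bounded, and vanishes outside $S$ because there $\Dc^\dag G_j=\Dc^\dag F_j=v_j=0$. We extend $R$ to $X$ by letting it be the identity on an algebraic complement of that subspace.

Now, take $h\in A$. Since $F_j-G_j$ is Lipschitz and supported in $S$, and since $h$ is smooth on $\Omega$,
\[
\langle v_j-Rv_j,h\rangle=\langle\Dc^\dag(F_j-G_j),h\rangle=\langle F_j-G_j,\Dc h\rangle=0.
\]
In addition, $\langle y,h\rangle=0$ for every $y\in Y$. Hence, $R$ is admissible.

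Finally, set $C_2\coloneqq 4c\gamma\sum_i\norm{a_i}$. Almost everywhere on $S$,
\[
\Big(\sum_{j=1}^m\abs{Rv_j}^{p'}\Big)^{1/p'}\le\sum_{i=1}^n\norm{a_i}\,\norm{\partial_iG}_B\le C_2(g+\eps).
\]
Therefore, the left hand side of the required inequality is at most
\[
C_2\norm g_{L^{p'}(\R^n,w')}+C_2\eps\Big(\int_Sw'\Big)^{1/p'}.
\]
Since $S$ does not depend on $\eps$, the inequality follows from~\eqref{eq:g}, with $C_0=2C_1C_2$, if $\eps$ is sufficiently small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:main}.]
We may assume that $\Omega$ is not empty. Endow the algebraic tensor product $X\otimes U$ with the projective norm
\[
\norm\tau_\wedge\coloneqq\inf\Big\{\sum_{j=1}^m\norm{v_j}_X\norm{u_j}_U\colon\tau=\sum_{j=1}^mv_j\otimes u_j\Big\},
\]
and consider the subspace $T\coloneqq Y\otimes U+X\otimes A$. Every admissible map $R$ induces a linear functional $\beta_R$ on $X\otimes U$ such that $\beta_R(v\otimes u)=\langle Rv,u\rangle$. By the definition of admissibility,
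\begin{equation}\label{eq:beta}
\beta_R(y\otimes u)=0\qquad\text{and}\qquad\beta_R(v\otimes h)=\langle v,h\rangle
\end{equation}
for every $y\in Y$, $u\in U$, $v\in X$, and $h\in A$. Thus, the restriction $\beta$ of $\beta_R$ to $T$ does not depend on $R$. Admissible maps exist by Proposition~\ref{prop:finite}.

Take a non-zero $\tau\in T$ and any representation $\tau=\sum_{j=1}^mv_j\otimes u_j$ with non-zero $v_j\in X$ and $u_j\in U$. Set $\mu_j\coloneqq\norm{v_j}_X\norm{u_j}_U$. Multiplying $v_j$ and dividing $u_j$ by the same positive number, we may assume that $\norm{v_j}_X^{p'}=\norm{u_j}_U^p=\mu_j$. If $R$ is the map which Proposition~\ref{prop:finite} associates with $v_1,\dots,v_m$, then H\"older's inequality gives
\[
\abs{\beta(\tau)}=\abs[\Big]{\sum_j\langle Rv_j,u_j\rangle}\le C_0\,\nu(p,w)\Big(\sum_j\mu_j\Big)^{1/p'}\Big(\sum_j\mu_j\Big)^{1/p}=C_0\,\nu(p,w)\sum_j\mu_j.
\]
Consequently, $\abs{\beta(\tau)}\le C_0\,\nu(p,w)\norm\tau_\wedge$. By the Hahn--Banach theorem, $\beta$ extends to a linear functional $\widetilde\beta$ on $X\otimes U$ which satisfies the same bound. Since $U$ is the dual of $X$, there is a linear operator $\Pi$ on $U$, with norm at most $C_0\,\nu(p,w)$, such that
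\[
\widetilde\beta(v\otimes u)=\langle v,\Pi u\rangle
\]
for every $v\in X$ and for every $u\in U$. The first equality in~\eqref{eq:beta} shows that $\Pi u$ annihilates $Y$, that is, $\Pi u\in A$. The second one shows that $\Pi h=h$ for every $h\in A$.
\end{proof}

By~\eqref{eq:nu}, Theorem~\ref{teo:main} gives the upper bound in Theorem~\ref{teo:plane} except for $p$ close to $1$. This range is covered by the classical argument of Bers~\cite{Bers}, which we recall.

\begin{lem}\label{lem:Bers}
Take $p\in[1,2)$ and an open subset $\Omega$ of $\C$. Then, there is a linear projection of $L^p(\Omega)$ onto $A^p(\Omega)$ with norm at most $(4-p)/(2-p)$.
\end{lem}

\begin{proof}
Arguing on each component, we may assume that $\Omega$ is connected. If $\C\setminus\Omega$ has at most one point, then Laurent expansions show that $A^p(\Omega)=\{0\}$. Otherwise, let $\varphi\colon\D\to\Omega$ be a universal covering, with group $\Gamma$ and a Borel fundamental domain $\mathcal F$. Set $s\coloneqq 2/p>1$ and $\dd\sigma(z)\coloneqq(1-\abs z^2)^{-2}\,\dd z$, where $\dd z$ is the area measure, and fix a branch of $(\varphi')^s$.

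Given $u\in L^p(\Omega)$, set $f\coloneqq(u\circ\varphi)(\varphi')^s$ and $\Phi(z)\coloneqq(1-\abs z^2)^s\abs{f(z)}$. Then, $\Phi$ is $\Gamma$-invariant and $\norm\Phi_{L^p(\mathcal F,\sigma)}=\norm u_{L^p(\Omega)}$. Consider the weighted Bergman projection
\[
(P_sf)(z)\coloneqq\frac{2s-1}\pi\int_\D\frac{(1-\abs\zeta^2)^{2s-2}}{(1-z\bar\zeta)^{2s}}f(\zeta)\,\dd\zeta.
\]
It reproduces the holomorphic functions for which the integral converges absolutely (cf.~\cite[Chapter 1]{HKZ}), and it commutes with $f\mapsto(f\circ\psi)(\psi')^s$ for every automorphism $\psi$ of $\D$, by a change of variables. In addition,
\[
(1-\abs z^2)^s\abs{(P_sf)(z)}\le\int_\D k(z,\zeta)\Phi(\zeta)\,\dd\sigma(\zeta),
\]
where
\[
k(z,\zeta)\coloneqq\frac{2s-1}\pi\left(\frac{(1-\abs z^2)(1-\abs\zeta^2)}{\abs{1-z\bar\zeta}^2}\right)^s.
\]
The kernel $k$ is symmetric and invariant under the automorphisms of $\D$, and
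\[
\int_\D k(z,\zeta)\,\dd\sigma(\zeta)=\frac{2s-1}{s-1}=\frac{4-p}{2-p}.
\]
By Schur's test on $\D/\Gamma$, the function $\int_\D k(\,\cdot\,,\zeta)\Phi(\zeta)\,\dd\sigma(\zeta)$ has norm at most $\frac{4-p}{2-p}\norm u_{L^p(\Omega)}$ in $L^p(\mathcal F,\sigma)$. In particular, the integral defining $P_sf$ converges absolutely at some point, hence locally uniformly on $\D$. Since $f$ and $(\varphi')^s$ obey the same transformation law under $\Gamma$, the holomorphic function $(P_sf)/(\varphi')^s$ is $\Gamma$-invariant. It is therefore of the form $(\Pi u)\circ\varphi$, and $\Pi$ is the required projection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:plane}.]
If $p\le 3/2$, then Lemma~\ref{lem:Bers} provides a projection with norm at most $5$. If $p\ge 3/2$, then $\max(p,p')\le 2p$, and it suffices to apply Theorem~\ref{teo:main} and~\eqref{eq:nu} to $\Dc=\bar\partial$ and $w=1$.

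For the lower bound, let $\Pi$ be a bounded projection of $L^p(\D)$ onto $A^p(\D)$. Averaging its conjugates by rotations, which does not increase the norm, we may assume that $\Pi$ commutes with rotations. For $k\ge1$, the holomorphic function $\Pi(\bar z^k)$ is then multiplied by $\ee^{-ik\vartheta}$ under the rotation by $\vartheta$, so that it vanishes. Consider $f(z)\coloneqq-\log(1-z)=\sum_{k\ge1}z^k/k$, and observe that the series converges absolutely in $L^p(\D)$. Hence, $\Pi(f-\bar f)=f$. On the one hand, $\abs{f-\bar f}\le\pi$, so that $\norm{f-\bar f}_{L^p(\D)}\le\pi^{1+1/p}$. On the other hand, $\abs f\ge p$ on the disc with centre $1-\ee^{-p}/2$ and radius $\ee^{-p}/2$, so that $\norm f_{L^p(\D)}\ge p\,\ee^{-2}(\pi/4)^{1/p}$. Thus, $\norm\Pi\ge p/(4\pi\ee^2)$.
\end{proof}

\section{Discretization}\label{sec:4}

Once a projection is available, one may argue as on the disc (cf.~\cite{LP,CoifmanRochberg}). In this section $\Omega$ is a non-empty open set, and either $p\in(1,\infty)$ and $w\in\Ar_p$, or $p=1$, $\Dc=\bar\partial$, and $w=1$ (in which case we set $[w]_1\coloneqq1$). By Theorems~\ref{teo:main} and~\ref{teo:plane}, there are $M\ge1$, depending only on $\Dc$, $p$, and $[w]_p$, and a projection $\Pi$ of $L^p(\Omega,w)$ onto $A^p_\Dc(\Omega,w)$ with $\norm\Pi\le M$. We write $w(Q)$ instead of $\int_Qw$.

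\begin{lem}\label{lem:sampling}
Take $\delta>0$. Then, there is a countable partition $(Q_j)_{j\in J}$ of $\Omega$ into dyadic cubes such that
\[
\norm[\Big]{u-\sum_{j\in J}u(x_j)\chi_{Q_j}}_{L^p(\Omega,w)}\le\delta\norm u_{L^p(\Omega,w)}
\]
for every choice of $x_j\in Q_j$, $j\in J$, and for every $u\in A^p_\Dc(\Omega,w)$.
\end{lem}

\begin{proof}
Consider the maximal dyadic cubes $W$ such that $\ell(W)\le1$ and $5W\subseteq\Omega$. They form a partition of $\Omega$, and the overlap of the cubes $2W$ is bounded in terms of $n$. Take $k\in\N$, and let the $Q_j$ be the cubes obtained by dividing each $W$ into $2^{kn}$ equal dyadic cubes. By~\eqref{eq:interior} and H\"older's inequality,
\[
\begin{split}
\sum_{Q_j\subseteq W}\int_{Q_j}\abs{u-u(x_j)}^pw&\le(C2^{-k})^p\,w(W)\Big(\frac1{\abs{2W}}\int_{2W}\abs u\Big)^p\\
&\le(C2^{-k})^p[w]_p\int_{2W}\abs u^pw.
\end{split}
\]
It then suffices to sum over $W$ and to choose $k$ sufficiently large.
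\end{proof}

\begin{teo}\label{teo:atomic}
Take $(Q_j)_{j\in J}$ and $(x_j)_{j\in J}$ as in Lemma~\ref{lem:sampling}, with $\delta=1/(2M)$, and define
\[
\mathcal S\colon A^p_\Dc(\Omega,w)\ni u\mapsto\big(w(Q_j)^{1/p}u(x_j)\big)_{j\in J}\in\ell^p(J;\C^N).
\]
Then, $\frac12\norm u\le\norm{\mathcal Su}\le\frac32\norm u$ for every $u\in A^p_\Dc(\Omega,w)$. In addition, there is a linear map $\mathcal T\colon\ell^p(J;\C^N)\to A^p_\Dc(\Omega,w)$, with norm at most $2M$, such that $\mathcal T\mathcal S$ is the identity.
\end{teo}

When $N=1$, this means that there are `atoms' $b_j\in A^p_\Dc(\Omega,w)$, namely the images under $\mathcal T$ of the canonical basis, such that $\norm{\sum_j\lambda_jb_j}\le 2M\norm\lambda_{\ell^p(J)}$ for every $\lambda\in\ell^p(J)$, and such that
\[
u=\sum_{j\in J}w(Q_j)^{1/p}u(x_j)\,b_j
\]
for every $u\in A^p_\Dc(\Omega,w)$, with unconditional convergence.

\begin{proof}
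The map $\mathcal I\colon\lambda\mapsto\sum_jw(Q_j)^{-1/p}\lambda_j\chi_{Q_j}$ is an isometry of $\ell^p(J;\C^N)$ into $L^p(\Omega,w)$, and $\norm{u-\mathcal I\mathcal Su}\le\norm u/(2M)$ by Lemma~\ref{lem:sampling}. This proves the first assertion. Since $\Pi u=u$, we also have $\norm{u-\Pi\mathcal I\mathcal Su}\le\norm u/2$. Hence, $\Pi\mathcal I\mathcal S$ is an automorphism of $A^p_\Dc(\Omega,w)$ whose inverse has norm at most $2$, and we may take $\mathcal T\coloneqq(\Pi\mathcal I\mathcal S)^{-1}\Pi\mathcal I$.
\end{proof}

\begin{cor}\label{cor:lp}
If $A^p_\Dc(\Omega,w)$ is infinite-dimensional, then it is isomorphic to $\ell^p$, and its Banach--Mazur distance from $\ell^p$ is bounded in terms of $\Dc$, $p$, and $[w]_p$. In particular, it has an unconditional basis.
\end{cor}

\begin{proof}
By Theorem~\ref{teo:atomic}, $\mathcal S$ identifies $A^p_\Dc(\Omega,w)$ with the range of the projection $\mathcal S\mathcal T$ of $\ell^p(J;\C^N)$, which has norm at most $3M$. By Pe\l czy\'nski's theorem~\cite{Pelczynski}, every infinite-dimensional complemented subspace of $\ell^p$ is isomorphic to $\ell^p$, and the proof of that theorem bounds the distance in terms of $p$ and the norm of the projection.
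\end{proof}

For $p\ge2$, the Bergman space of a plane domain is either trivial or infinite-dimensional, whereas for $p<2$ it may have finite positive dimension (cf.~\cite[Theorem 2.2]{BhatNandi}). Thus, for $p\ge2$, the spaces $A^p(\Omega)$ with $\Omega\subseteq\C$ fall into exactly two isomorphism classes, those of $\{0\}$ and $\ell^p$.

\section{Duality}\label{sec:5}

In this section we take $p\in(1,\infty)$, $w\in\Ar_p$, and an open subset $\Omega$ of $\R^n$. We denote with $\Pi$ the projection of Theorem~\ref{teo:main}, and we set $M\coloneqq C_0\,\nu(p,w)$.

\begin{cor}\label{cor:dual}
There is a linear map $\mathcal E$ from the dual of $A^p_\Dc(\Omega,w)$ into $L^{p'}(\Omega,w')$ such that
\[
\lambda(u)=\langle\mathcal E\lambda,u\rangle\qquad\text{and}\qquad\norm\lambda\le\norm{\mathcal E\lambda}_{L^{p'}(\Omega,w')}\le M\norm\lambda
\]
for every continuous linear functional $\lambda$ on $A^p_\Dc(\Omega,w)$ and for every $u\in A^p_\Dc(\Omega,w)$. In addition, $L^{p'}(\Omega,w')$ is the topological direct sum of the range of $\mathcal E$ and of the closure of $\Dc^\dag C^\infty_c(\Omega)$.
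\end{cor}

\begin{proof}
Let $\mathcal E\lambda$ be the function which represents $\lambda\circ\Pi$; the first assertion is then clear. The range of $\mathcal E$ is the range of the transpose of $\Pi$, which is a bounded projection. The kernel of this projection is the annihilator of $A^p_\Dc(\Omega,w)$, which is the closure of $\Dc^\dag C^\infty_c(\Omega)$ by the bipolar theorem.
\end{proof}

\begin{cor}\label{cor:solution}
Let $\mathcal Y$ be the space of the distributions $\Dc u$ on $\Omega$, for $u\in L^p(\Omega,w)$. Then, there is a linear map $\mathcal R\colon\mathcal Y\to L^p(\Omega,w)$ such that $\Dc\mathcal Rf=f$ and
\[
\norm{\mathcal Rf}_{L^p(\Omega,w)}\le(1+M)\inf\big\{\norm u_{L^p(\Omega,w)}\colon\Dc u=f\big\}
\]
for every $f\in\mathcal Y$.
\end{cor}

\begin{proof}
Two solutions in $L^p(\Omega,w)$ of $\Dc u=f$ differ by an element of $A^p_\Dc(\Omega,w)$. Therefore, $\mathcal Rf\coloneqq u-\Pi u$ does not depend on the chosen solution $u$, and has the required properties.
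\end{proof}

\end{document}
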